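\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathcal T}
\newcommand{\bb}{\mathfrak b}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\ho}{\widehat\omega}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\leak}{leak}
\DeclareMathOperator{\Var}{Var}

\title{The Wulff crystal for isoperimetry in high-dimensional percolation becomes a ball at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

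\begin{document}
\maketitle

\begin{abstract}
Large isoperimetric sets in the infinite cluster of supercritical bond percolation on $\Z^d$ have a deterministic limit shape, the Wulff crystal. We prove that for every $d\ge11$ the normalized Wulff crystal converges to a Euclidean ball as $p\downarrow p_c$. This is the high-dimensional version of a conjecture of Biskup, Louidor, Procaccia and Rosenthal. Following the strategy used by Yao on the triangular lattice, we identify the boundary norm with a first-passage quantity that has an isotropic near-critical limit. Here this quantity is the maximal flux through a $3$-regular tree with Brownian edges. The identification also gives the first-order asymptotics of the norm, with a constant that does not depend on $d$.
\end{abstract}

\noindent\textbf{Keywords:} percolation; isoperimetry; Wulff crystal; flow constant; high dimensions.

\section{Introduction}
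\subsection{The model and main result}
Among the subsets of a supercritical percolation cluster with a given large volume, those with the fewest open boundary edges have a deterministic shape. This was proved by Biskup, Louidor, Procaccia and Rosenthal \cite{BLPR} in the plane, and by Gold \cite{Gold} and Dembin \cite{Dem} in higher dimensions. For a fixed parameter, the shape has no reason to be more symmetric than the lattice. This paper is about the emergence of full rotational symmetry near the critical point.

Let $\PP_p$ be nearest-neighbour Bernoulli bond percolation on $\Z^d$, with critical point $p_c$. Let $\C(x)$ be the vertex set of the open cluster of $x$, and put $\C=\C(0)$. Write
\[
\theta_p=\PP_p(|\C|=\infty),\qquad \tau_p(x)=\PP_p(0\lr x),\qquad \chi(p)=\E_p|\C|.
\]
We use $|x|$ for the Euclidean norm, $\Lambda_r=[-r,r]^d\cap\Z^d$ and $\Lambda_r(x)=x+\Lambda_r$.

Given a unit vector $u$, take a $(d-1)$-dimensional cube of side $M$ centred at $0$ in $u^\perp$, called the \textbf{base}. The \textbf{cylinder} is the sum of the base and $[-\sqrt M,\sqrt M]u$. Let $F_M(u)$ be the least number of open edges in a set of edges that separates, inside the cylinder, its boundary vertices with $u\cdot x<0$ from those with $u\cdot x>0$. For $p>p_c$ the limit
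\[
\beta_p(u)=\lim_{M\to\infty}M^{1-d}F_M(u)
\]
exists almost surely and in $L^1$, and extends to a norm on $\R^d$; see \cite{RT} and \cite[Section 3]{Dem}. This is the \textbf{boundary norm}, or flow constant. The \textbf{Wulff crystal} is
\[
W_p=\{x\in\R^d: u\cdot x\le\beta_p(u)\text{ for all unit vectors }u\},
\]
and $\widehat W_p$ is its dilate of volume one. Its role is explained by the following result.

\begin{theorem}[Theorems 1 and 2 in \cite{Dem}]
Let $p>p_c$ and condition on $|\C|=\infty$. Let $H_n$ minimize the ratio of open edge boundary to volume among connected sets $0\in H\subset\C$ with $|H|\le n^d$. Then, almost surely, $n$ times the minimal ratio converges to a constant, and
\[
\inf_{x\in\R^d}n^{-d}\big|H_n\triangle\big(\C\cap n(x+\theta_p^{-1/d}\widehat W_p)\big)\big|\to0 .
\]
\end{theorem}

It was conjectured in \cite{BLPR} that the planar crystal becomes round as $p\downarrow p_c$. The conjecture reappears in Section 1.5 of Gold's paper on $d\ge3$ \cite{Gold}. Yao \cite{Yao} proved its analogue for site percolation on the triangular lattice. As far as we know, no case with $d\ge3$ has been settled. We settle all dimensions in which mean-field behaviour is established.

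\begin{theorem}[Main result]\label{main}
Let $d\ge11$. As $p\downarrow p_c$, we have $\beta_p(u)/\beta_p(e_1)\to1$ uniformly over unit vectors $u$, and $\widehat W_p$ converges in the Hausdorff metric to the centred Euclidean ball of volume one. Moreover, for every $s>0$,
\[
\lim_{\e\downarrow0}\beta_{p_c+s\e}(e_1)/\beta_{p_c+\e}(e_1)=s^{5/2}.
\]
\end{theorem}

\noindent\emph{Idea of the proof.} The key step of \cite{Yao} is to recognize the boundary norm, by a min-max duality, as a first-passage constant that can be evaluated in a rotation-invariant near-critical limit. We follow this plan, but must construct the limit. By Menger's theorem, $\beta_p$ counts edge-disjoint open paths. We view percolation at $p_c+\e$ as a graph whose vertices are the clusters at $p_c-L\e$. As $\e\downarrow0$ this graph converges locally to a branching tree. As $L\to\infty$, the part of the tree that can carry a flow becomes a $3$-regular tree with long edges, whose displacements are isotropic by the central limit theorem. Local convergence gives only an upper bound on $\beta_p$. For the lower bound we show that a cheap cut cannot separate the ends of paths that arrive in the same box.

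\subsection{Ingredients from high-dimensional percolation}
From now on $d\ge11$. Put $G_j(x)=(1+|x|)^{2j-d}$, so that $G_i*G_j\le CG_{i+j}$ for $i+j\le5$.

\begin{theorem}\label{inputs}
With constants depending only on $d$, for $p_c/2\le q<p_c<p$ and $n\ge1$:
\begin{enumerate}[(a)]
\item $\tau_{p_c}\asymp G_1$ \cite{Hara,FH};
\item $\chi(q)\asymp(p_c-q)^{-1}$, $\theta_p\le C(p-p_c)$ and $\PP_{p_c}(|\C|\ge n)\le Cn^{-1/2}$ \cite{AN,BA};
\item $\tau_q(x)\le CG_1(x)e^{-c\sqrt{p_c-q}\,|x|}$ and $\PP_q(0\lr\partial\Lambda_n)\le Cn^{-2}e^{-c\sqrt{p_c-q}\,n}$ \cite{HMS};
\item $\PP_{p_c}(x\lr y\text{ in }\Lambda_{2n})\ge cG_1(x-y)$ for $x,y\in\Lambda_n$ \cite{CH}.
\end{enumerate}
\end{theorem}

We also use the BK inequality, the mass-transport principle \cite{AL}, and the tree-graph inequalities \cite{AN}. Writing $\chi=\chi(q)$ and $\tau=\tau_q$, the latter give
\begin{equation}\label{tg}
\E_q|\C|^k\le C_k\chi^{2k-1},\qquad \E_q[|\C|;z\in\C]\le\chi\,\tau^{*2}(z).
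\end{equation}
Define
\[
\xi_2(q)^2=\chi^{-1}\sum_xx_1^2\tau(x),\qquad \Theta(q)=\frac{\chi^3\,\xi_2(q)}{(\E_q|\C|^2)^2}.
\]
By (b), $\E_q[|\C|;|\C|\le s\chi^2]\le C\sqrt s\,\chi$, so $\E_q|\C|^2\asymp\chi^3$. Similarly $\xi_2^2\asymp\chi$, by (c) and the bound $\sum_{|x|\le r}\tau(x)\le Cr^2$. Hence $\Theta(q)\asymp(p_c-q)^{5/2}$.

A \textbf{flow} is an antisymmetric function $f$ on the directed edges of a graph with $|f|\le1$. Its \textbf{divergence} at a vertex is the sum of $f$ over the outgoing edges. Give the edges of the $3$-regular tree independent antisymmetric labels $Y(e)$ with characteristic function $(1+t^2/2)^{-1}$. This is the law of Brownian motion at an exponential time. Set
\[
\bb=\sup\E[f(e)Y(e)],
\]
where the supremum is over automorphism-invariant joint laws of $Y$ and a divergence-free flow $f$. Theorem \ref{main} will follow from the next identification.

\begin{proposition}\label{key}
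We have $\bb>0$, and for every unit vector $u$,
\[
\lim_{L\to\infty}\limsup_{\e\downarrow0}\left|\frac{\beta_{p_c+\e}(u)}{2L^{-5/2}\,\Theta(p_c-L\e)}-\bb\right|=0 .
\]
\end{proposition}

\subsection{Related work and open problems}
\begin{itemize}
\item Besides \cite{Yao}, planar roundness theorems for a different Wulff crystal were proved by Duminil-Copin \cite{DC} and by Manolescu and Mohanarangan \cite{MM}.
\item Gu, Hutchcroft and Li \cite{GHL} recently obtained diffusivity and metric exponents for slightly supercritical percolation in very high dimensions. A shape theorem needs more than exponents: the norm must be known up to a factor $1+o(1)$. The picture of the backbone as a network of nodes and long links is that of de Gennes \cite{dG}. At criticality, super-Brownian limits were obtained by Blanc-Renaudie and Hutchcroft \cite{BH}.
\item Lemma \ref{lln} is an averaged mixing property of the incipient infinite cluster; compare \cite{HJ,CCHS}. The susceptibility asymptotics in Lemma \ref{rho} is known, see \cite{Bl}. We prove both because we need these particular forms. Sprinkling between slightly subcritical clusters was used to obtain scaling limits in \cite{BBN}. The union bound in Lemma \ref{iso} goes back to \cite{AKS}, and opening whole segments is an enhancement in the spirit of \cite{AG}.
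\item Theorem \ref{main} remains open for $3\le d\le10$. We do not know the value of $\bb$.
\end{itemize}

\subsection{Outline}
Section \ref{s2} treats the local statistics of large subcritical clusters. Section \ref{s3} defines the cluster graph, finds its local limit and studies flows on the limit. Proposition \ref{key} is proved in Section \ref{s4}, and Theorem \ref{main} in Section \ref{s5}.

\section{Local statistics of large subcritical clusters}\label{s2}
\subsection{A law of large numbers for patterns}
\begin{lemma}\label{lln}
For $A\subset\Lambda_r$ there is a number $\nu_r(A)$ such that the variables $g_x=\one\{\C(x)\cap\Lambda_r(x)=x+A\}-\nu_r(A)$ satisfy, as $q\uparrow p_c$ and $k\to0$ in $\R^d$,
\[
\E_q[|\C|g_0]=o(\chi),\qquad \E_q\Big[|\C|^{-1}\Big|\sum_{x\in\C}e^{ik\cdot x}g_x\Big|^2\Big]=o(\chi).
\]
\end{lemma}
\begin{proof}
For functions $g,h$ of the configuration, with translates $g_x,h_x$, put
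\[
[g,h]=\sum_xe^{ik\cdot x}\E_q[g_0h_x;0\lr x].
\]
By mass transport, the second expression in the lemma is $[g,g]$. We prove the following claim. If $g\in[0,1]$ depends only on the edges of a box $\Lambda_r$ and $\eta>0$, then there is $\nu\in[0,1]$ with
\begin{equation}\label{claim}
\limsup\chi^{-1}|[g-\nu,h]|\le\eta\qquad\text{for }h=1\text{ and }h=g.
\end{equation}
Taking $h=1$ and $k=0$ shows that $\E_q[|\C|g_0]/\chi$ has a limit $\nu(g)$, within $\eta$ of $\nu$. Hence $[g-\nu(g),g-\nu(g)]=o(\chi)$.

The lemma then follows on approximating $\C\cap\Lambda_r$ by the set of $z\in\Lambda_r$ connected to $0$ inside $\Lambda_{r'}$. Indeed, by BK, the expectation of $|\C|$ on the event that these sets differ is at most
\[
\chi\sum_{z\in\Lambda_r}\sum_x\PP_{p_c}(\text{an open self-avoiding path from $0$ to $z$ visits $x$ and leaves }\Lambda_{r'}).
\]
The double sum tends to $0$ as $r'\to\infty$, by dominated convergence.

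\textbf{Step 1.} (Planting a segment.) Let $v=Re_1$, and let $I_y$ be the segment of $R$ edges from $y$ to $y+v$. Choose scales $n_1<\dots<n_J$. Let $w_j$ be the multiple of the indicator of $\Lambda_{2n_j}\setminus\Lambda_{n_j}$ with $\sum_yw_j(y)\tau_{p_c}(y)=1$, so that $w_j\le Cn_j^{-2}$. Put $w=J^{-1}\sum_jw_j$. The parameters will be taken large in the order $R,J,n_1,\dots,n_J$, before $q\uparrow p_c$. Define
\begin{gather*}
E_{x,y}=\{0\lr y,\ y+v\lr x,\ 0\nlr x\},\\
Z_{x,y}=q^{-R}\one\{I_y\text{ open}\}\,\PP_q(E_{x,y}\mid\omega\text{ off }I_y),\qquad Z_x=\sum_yw(y)Z_{x,y}.
\end{gather*}
Then $Z_x=0$ unless $0\lr x$, and for every bounded $F$,
\begin{equation}\label{plant}
\E_q[FZ_{x,y}]=\E_q[F(\omega\cup I_y);E_{x,y}].
\end{equation}

\textbf{Step 2.} (The two sides decouple.) Reveal the set $\Gamma$ of vertices connected to $\Lambda_r$ and all edges touching it. This determines $g_0$ and $\{0\lr y\}$. On the other edges use an independent configuration $\omega'$. The variables $h_x(\omega)\one\{y+v\lr x,0\nlr x\}$ and $h_x(\omega')\one\{y+v\lr x\text{ in }\omega'\}$ agree unless one of the following happens:
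\begin{enumerate}[(i)]
\item $y+v\in\Gamma\setminus\C(0)$ and $y+v\lr x$ in $\omega$;
\item an $\omega'$-open self-avoiding path from $y+v$ to $x$ meets $\Gamma$;
\item $y+v\lr x$ in $\omega'$ and $\Lambda_r(x)$ meets $\Gamma$.
\end{enumerate}
Intersect with $\{0\lr y\}$ and sum over $x$. By BK, (iii) contributes $O(1)$, while (i) and (ii) contribute at most
\[
C\chi\sum_zG_1(z)G_1(y-z)G_2(y+v-z)+C_{r,R}\,\chi\,G_1(y)G_2(y).
\]
After summation against $w_j$, this is at most $\chi(CG_3(v)+C_{r,R}n_j^{4-d})$. Opening $I_y$ does not change $g_0$, and changes $h_x$ for boundedly many $x$. Set $\nu=\sum_yw(y)\E_{p_c}[g_0;0\lr y]$, and apply the estimate to $g-\nu$ and to $1$. Since $w$ has finite support and $k\to0$, we obtain
\begin{equation}\label{first}
\begin{split}
\limsup\chi^{-1}\Big|\sum_xe^{ik\cdot x}\E_q[(g_0-\nu)h_xZ_x]\Big|&\le\eta_1,\\
\liminf\chi^{-1}\sum_x\E_qZ_x&\ge1-\eta_1,
\end{split}
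\end{equation}
where $\eta_1=CG_3(v)+C_{r,R}n_1^{4-d}$.

\textbf{Step 3.} (Second moment.) If $Z_{x,y}Z_{x,y'}>0$, every open path from $0$ to $x$ meets both segments. Thus
\[
\sum_x\E_q[Z_{x,y}Z_{x,y'}]\le C_R\,\chi\,(G_1(y)+G_1(y'))G_1(y-y'),
\]
and pairs on the same scale contribute at most $C_R\chi/J$ to $\sum_x\E_qZ_x^2$.

Now let $y,y'$ be on scales $j<j'$. Two applications of \eqref{plant} give
\[
\E_q[Z_{x,y}Z_{x,y'}]=\PP_q(\omega\cup I_{y'}\in E_{x,y},\ \omega\cup I_y\in E_{x,y'}).
\]
On this event both segments are needed to join $0$ to $x$. So in $\omega$ the cluster $\C(0)$ meets exactly one of them, and $\C(x)$ meets only the other.

If $\C(0)$ meets $I_{y'}$, a third cluster joins the segments. The weighted contribution of this case is at most $C_R\chi(n_j/n_{j'})^{d-2}$. Otherwise $0\lr y$, $y'+v\lr x$, and each of $\C(y+v)$ and $\C(y')$ meets both segments. If these two clusters differ, the contribution is at most $C_R\chi n_{j'}^{2-d}$. If they coincide, BK bounds it by
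\[
\chi\sum_{y,y'}w_j(y)\tau_{p_c}(y)\,w_{j'}(y')\tau_{p_c}(y'-y-v)\le\chi(1+Cn_j/n_{j'}),
\]
because the shift by $y+v$ only affects the boundary of the annulus.

Together with \eqref{first}, this makes $\limsup\chi^{-1}\sum_x\E_q[(Z_x-1)^2;0\lr x]$ as small as we wish. By Cauchy--Schwarz we may replace $Z_x$ by $\one\{0\lr x\}$ in the first line of \eqref{first}. This proves \eqref{claim}.
\end{proof}

\subsection{Two adjacent clusters}
Let $e(A,A')$ be the number of lattice edges between $A$ and $A'$, and put
\[
U(A,A')=\one\{A\cap A'=\emptyset\}(1-q)^{-e(A,A')}.
\]
If $x\in A$ and $y\notin A$, then
\begin{equation}\label{U}
\PP_q(\C(y)=A'\mid\C(x)=A)=U(A,A')\,\PP_q(\C(y)=A').
\end{equation}
Let $y$ be a neighbour of $0$, and let $\C'$ be its cluster in an independent configuration. Write $U_H=U\one\{e\le H\}$ and $U_{H,r}=U_H(\C\cap\Lambda_r,\C'\cap\Lambda_r(y))$. With $q=p_c$ in $U_H$, define
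\[
\rho_{H,r}=\sum_{y\sim0}\sum_{A,A'\subset\Lambda_r}\nu_r(A)\nu_r(A')U_H(A,y+A').
\]

\begin{lemma}\label{rho}
As $r\to\infty$ and then $H\to\infty$,
\begin{equation}\label{Uloc}
\sup_{p_c/2\le q<p_c}\chi^{-2}\,\E\big[|\C||\C'|\,|U(\C,\C')-U_{H,r}|\big]\to0,
\end{equation}
and $\rho_{H,r}$ tends to a number $\rho\in(0,\infty)$. Moreover, $\rho\chi(q)(p_c-q)\to1-p_c$ as $q\uparrow p_c$.
\end{lemma}
\begin{proof}
By \eqref{U}, BK and \eqref{tg},
\[
\E[|\C||\C'|\,e(\C,\C')U(\C,\C')]\le C\chi^2\sum_zG_2(z)^2\le C\chi^2.
\]
So replacing $U$ by $U_H$ costs at most $C\chi^2/H$. The function $U_H$ is bounded. It equals $U_{H,r}$ unless the two clusters come within distance one outside $\Lambda_{r-2}$. By \eqref{tg}, this event costs at most $C_H\chi^2\sum_{z\notin\Lambda_{r-2}}G_2(z)^2$. This proves \eqref{Uloc}.

Russo's formula and \eqref{U} give $(1-q)\chi'(q)=\sum_{y\sim0}\E[|\C||\C'|U(\C,\C')]$. By Lemma \ref{lln}, the same sum with $U_{H,r}$ equals $(\rho_{H,r}+o(1))\chi^2$. Hence $(1-q)\chi'/\chi^2$ and $\rho_{H,r}$ have a common finite limit $\rho$. Integrating $\chi'/\chi^2$ from $q$ to $p_c$ gives the last assertion, and Theorem \ref{inputs}(b) gives $\rho>0$.
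\end{proof}

\section{The cluster graph}\label{s3}
\subsection{Definitions of the cluster graph and the limiting tree}
Fix a large real number $L$, and let $\e\downarrow0$. Put
\begin{gather*}
p=p_c+\e,\qquad q=p_c-L\e,\qquad \delta=\frac{p-q}{1-q},\\
\xi=\e^{-1/2},\qquad N=\e^3\xi^d,\qquad\gamma=L^{-10},\qquad\lambda=1+1/L.
\end{gather*}
By Lemma \ref{rho}, $\rho\delta\chi\to\lambda$. Let $\omega\sim\PP_q$ and $\omega^+\sim\PP_\delta$ be independent, so that $\omega\cup\omega^+\sim\PP_p$. Independently, each vertex is a \textbf{ghost} with probability $(\gamma\chi)^{-2}$. Clusters are those of $\omega$ unless stated otherwise. A \textbf{link} is an edge of $\omega^+$ joining different clusters. A \textbf{blob} is a cluster $B$ that contains a ghost and satisfies
\[
\gamma\chi^2\le|B|\le\chi^2/\gamma,\qquad \diam B\le L^{-1/4}\xi.
\]
The \textbf{cluster graph} $\G$ is the multigraph formed by the blobs and the links between them. With $C$ independent of $L$,
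\begin{equation}\label{bad}
\E[|\C|(1+\xi^{-1}\diam\C);\ \C\text{ is not a blob}]\le CL^{-5}\chi.
\end{equation}
Indeed, a large diameter contributes $Ce^{-cL^{1/4}}\chi$, by Cauchy--Schwarz, \eqref{tg} and Theorem \ref{inputs}(c). Among the other clusters, the small ones contribute $C\sqrt\gamma\chi$, the large ones $C\gamma\chi$, and the remaining ones without a ghost $Ce^{-1/\gamma}\chi$.

Let $c(B)$ be the lexicographically first vertex of a cluster $B$. The \textbf{position} of $x\in B$ is $\bar x=(x-c(B))/\xi$. We mark each blob with the measure $\mu_B=\chi^{-2}\sum_{x\in B}\delta_{\bar x}$, and each end of a link with its position. The marks lie in a compact space. We may therefore work along a subsequence on which
\[
\chi\,\PP(\C\text{ is a blob},\ \mu_\C\in\cdot\,)
\]
converges weakly to a finite measure $\pi$. All statements below hold for every such subsequence.

Write $s=s(\mu)$ for the total mass of $\mu$, and $m_k=\int s^k\,d\pi$. By mass transport, the image of $\pi(d\mu)\mu(dx)\mu(dx')/s$ under $x-x'$ is the limit of $\chi^{-1}\sum_z\PP(z\in\C,\ \C\text{ is a blob})\delta_{z/\xi}$. Let $\sigma^2$ be its second moment in direction $u$. By lattice symmetry, \emph{$\sigma$ does not depend on the unit vector $u$}. Theorem \ref{inputs}, \eqref{tg}, \eqref{bad} and Cauchy--Schwarz give, uniformly in $L$,
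\begin{equation}\label{mom}
m_1=1-O(L^{-5}),\qquad m_2\asymp1,\qquad m_3=O(1),\qquad\sigma^2\asymp L^{-1},
\end{equation}
and the fourth moment of $x-x'$ is $O(L^{-2})$. For the same reason, $b_L:=2\sigma m_2^{-2}L^{-5/2}\asymp L^{-3}$ satisfies
\begin{equation}\label{bL}
\limsup_{\e\downarrow0}\left|\frac{\chi^{-3}\xi\,b_L}{2L^{-5/2}\Theta(q)}-1\right|\le CL^{-2}.
\end{equation}

The \textbf{limiting tree} $\T$ is defined as follows. The mark of the root is distributed according to the finite measure $\pi(d\mu)/s$. A vertex with mark $\mu$ has a Poisson process of children with intensity
\begin{equation}\label{child}
\lambda\,\mu(dx)\,\pi(d\mu')\,\mu'(dx')/s(\mu').
\end{equation}
Here $\mu'$ is the mark of the child, and $x,x'$ are the positions of the two ends of the link. The \textbf{displacement} of this directed link is $\Delta=x-x'$.

On the lattice, \textbf{intensity} means expected amount per site. On $\T$ it means the integral against the unnormalized law just described, which corresponds to $\chi^3$ times lattice intensity.

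\begin{proposition}\label{local}
The marked graph $\G$, rooted at a typical blob, converges locally to $\T$, and $\chi^3$ times the intensity of blobs tends to $\int s^{-1}d\pi$. The degree of the root is uniformly integrable. The number of blobs in any ball of fixed radius around the root has bounded moments.
\end{proposition}

\subsection{Proof of Proposition \ref{local}}
Constants in this proof may depend on $L$. Blobs have intensity of order $\e^3$, and the law of a typical blob is comparable to that of $\C$ given that $\C$ is a blob. Call a cluster \emph{large} if it has at least $\gamma\chi^2$ vertices. By \eqref{tg},
\begin{equation}\label{large}
\PP(\C\text{ large})\le C\e,\qquad\PP(z\in\C,\ \C\text{ large})\le C\e\,\tau^{*2}(z).
\end{equation}

\textbf{Step 1.} (Balls and cycles.) Explore from the root, revealing the links at each blob $B$ and the clusters at their ends. By BK, given the past, the number of new large clusters has $k$th factorial moment at most $(2d|B|\delta\cdot C\e)^k\le C^k$. So balls have bounded moments. By mass transport and Cauchy--Schwarz, any stationary family of blobs of intensity $o(\e^3)$ misses a fixed ball around the root with probability tending to one.

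By BK and \eqref{large}, cycles of length $k\ge2$ have intensity at most
\[
(C\delta\e)^k\chi^{2(k-2)}\|\tau^{*2}\|_2^2=O(\e^4).
\]
Thus $\G$ is locally a tree. The case $k=2$ controls multiple links, so the degree is uniformly integrable.

\textbf{Step 2.} (The neighbours of a blob.) Let $f,f'$ be Lipschitz functions of a position, and let $F$ be a continuous function of a mark. Put
\[
\Phi_y=\one\{\C(y)\text{ is a blob}\}F(\mu_{\C(y)})f'(\bar y),\qquad
X_B=\delta\sum_{x\in B}\ \sum_{y\sim x,\,y\notin B}f(\bar x)\Phi_y.
\]
We claim that, for a typical blob $B$,
\begin{equation}\label{profile}
X_B-\rho\delta\,\E[\Phi_0]\sum_{x\in B}f(\bar x)\longrightarrow0\quad\text{in probability}.
\end{equation}

Given $B$, the configuration off $B$ is independent percolation. Two clusters in it can be coupled with two independent clusters so that they agree unless the independent ones intersect. When they differ, the second true cluster either equals the first or is contained in its independent copy. Hence \eqref{large} gives
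\[
|\operatorname{Cov}(\Phi_y,\Phi_{y'}\mid B)|\le C\e\tau^{*2}(y-y')+C\e^2\tau^{*4}(y-y').
\]
Using \eqref{large} once more to average over $B$, and the boundedness of $G_2*G_3$, we get
\[
\E\Var(X_B\mid B)\le C\e^{-3}\delta^2\e\,(\e+\e^2\chi)=O(\e).
\]

Now compute $\E[X_B\mid B]$ from \eqref{U}. Replacing $U$ by $U_{H,r}$ causes an $L^1$ error bounded by a constant times the left side of \eqref{Uloc}, because $\one\{\C\text{ large}\}\le C\e^2|\C|$. What remains is a finite linear combination, with coefficients $\delta U_H(A,y+A')$, of the products
\[
\E[\Phi_0;\C\cap\Lambda_r=A']\cdot\sum_{x\in B}f(\bar x)\one\{B\cap\Lambda_r(x)=x+A\}.
\]
By Lemma \ref{lln}, every Fourier coefficient of the signed measure $|B|^{-1}\sum_{x\in B}g_x\delta_{\bar x}$ tends to zero in probability. This measure has bounded variation and support, so its integral against any continuous function tends to zero too. The second factor is therefore $\nu_r(A)\sum_{x\in B}f(\bar x)+o(\chi^2)$. By mass transport, the first is $\nu_r(A')\E\Phi_0+o(\e)$. Letting $r$ and then $H$ tend to infinity proves \eqref{profile}.

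\textbf{Step 3.} (Conclusion.) Condition on $\omega$ and the ghosts. The links from $B$ to other blobs then form a Bernoulli process with small atoms. By \eqref{profile}, its marked intensity is weakly close to \eqref{child} with $\mu=\mu_B$, except for a family of blobs of intensity $o(\e^3)$. Explore a fixed ball breadth first. By Step 1, with probability tending to one we meet neither that family nor a cycle. Edges leading back to processed blobs may be given fresh variables. With probability tending to one none of these is open, by the cycle bound with $2\delta$ in place of $\delta$. Poisson approximation at each step now gives the convergence. \qed

\subsection{Flows on the limiting tree}
As a local limit, $\T$ is unimodular. We consider flows $f$ that are jointly unimodular with $\T$. The \textbf{flux} $J(f)\in\R^d$ is the intensity of $f(e)\Delta(e)$ over undirected links, and $\leak(f)$ is the intensity of the absolute divergence.

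\begin{proposition}\label{tree}
The following hold as $L\to\infty$, uniformly in $\pi$ and $u$.
\begin{enumerate}[(i)]
\item If $\leak(f)\le L^{-6}$, then $u\cdot J(f)\le(\bb+o(1))b_L$.
\item There is a divergence-free flow $f$, which is a measurable function of $\T$, such that the total outflow at each vertex is at most $1$ and $u\cdot J(f)\ge(\bb-o(1))b_L$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1.} (A trivalent skeleton.) Call a directed link \emph{infinite} if the subtree beyond it is infinite. A vertex of mass $s$ has a Poisson$(ts)$ number of infinite links to children, where $t$ is the largest fixed point of $\Psi(t)=\lambda\int(1-e^{-ts})d\pi$. Concavity and \eqref{mom} give
\[
t=\frac{2}{Lm_2}(1+O(L^{-1})).
\]
An infinite link is followed by $k\ge1$ infinite links with probability
\[
P_k=\frac\lambda t\int e^{-ts}\frac{(ts)^k}{k!}\,d\pi.
\]
Thus $P_2=L^{-1}(1+O(L^{-1}))$, $P_{\ge3}=O(L^{-2})$ and $P_1=\Psi'(t)$.

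Call a directed link \emph{trim} if it starts an infinite ray along which every link is followed by at most two infinite links. The probability $y$ that an infinite link is trim is the largest root of $y=P_1y+P_2(2y-y^2)$. So $1-y=P_{\ge3}/P_2=O(L^{-1})$.

The \emph{core} consists of the links that are infinite in both directions, and the \emph{skeleton} of those that are trim in both directions. Their intensities are $t^2/2\lambda$ and $t^2y^2/2\lambda$. Skeleton vertices have degree $2$ or $3$. As one moves away from the root along the skeleton, each new vertex independently has degree $3$ with probability $P_2y$. So each component of the skeleton is a $3$-regular tree whose edges are replaced by independent \emph{chains} of geometric length. The intensity of chains is
\[
P_2y^3t^2/2\lambda=(2+o(1))m_2^{-2}L^{-3}.
\]

The mark of an interior vertex of a chain has law proportional to $e^{-ts}(1+(1-y)ts)\,s\,d\pi$. Its entrance and exit positions are independent with law $\mu/s$. The factor $e^{-ts}(1+(1-y)ts)$ lies in $[1-ts,1]$. By \eqref{mom}, the increment $u\cdot(\text{exit}-\text{entrance})$ is therefore symmetric, with variance $(1+o(1))\sigma^2$ and fourth moment $O(\sigma^4)$.

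Let $\sigma\sqrt L\,Y_L(e)$ be the sum of these increments along the chain $e$. The $Y_L(e)$ are independent and symmetric, with bounded second moments. Their characteristic function tends to that of $Y$, by the formula for a geometric sum. The total $u$-displacement of the chain is $\sigma\sqrt L\,Y_L(e)+O(L^{-1/4})$. Consequently, a flow supported on the skeleton and constant along chains satisfies
\begin{equation}\label{flux}
u\cdot J(f)=\big(\E[f(e)Y_L(e)]+o(1)\big)b_L,
\end{equation}
where $e$ is a typical chain.

\textbf{Step 2.} (Proof of (ii).) Couple $Y_L(e)$ with $Y(e)$, symmetrically and independently over chains, so that $\E|Y_L(e)-Y(e)|\to0$. Take a nearly optimal flow in the definition of $\bb$. By conditioning, we may assume that it is an equivariant function of $Y$. Run it along the chains and take its conditional expectation given $\T$. A divergence-free flow has outflow at most $1$ at a vertex of degree at most $3$. Now use \eqref{flux}.

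\textbf{Step 3.} (Proof of (i).) Recall that $|\Delta|\le2L^{-1/4}$. Delete the leaves of $\T$, setting $f=0$ on their links. This does not increase the leak, and it changes $f$ by at most $\leak(f)$ in intensity. Repeat this $n=\lceil L^2\rceil$ times. The remaining links outside the core have intensity $(t_n^2-t^2)/2\lambda$, where $t_0=\lambda m_0\le2/\gamma$ and $t_{k+1}=\Psi(t_k)$. Since $0\le t_n-t\le P_1^nt_0$, this is smaller than any power of $L$. Set $f=0$ on those links too.

The core links outside the skeleton have intensity $O(L^{-3})$. Those attached to skeleton vertices have intensity $O(t^3(1-y))=O(L^{-4})$. We have therefore obtained a flow on the skeleton with leak $O(L^{-4})$, and have changed the flux by $o(L^{-3})$.

For a typical chain, the sum $D$ of the absolute divergences along it has mean $O(L^{-1})$. Replace $f$ on each chain by its average. If the chain has $k$ links, its contribution to the flux changes by at most $2L^{-1/4}k\min(2,D)$. Separating the event $k>L^{9/8}$ shows that the mean change is $O(L^{-1/8})$.

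We now have an invariant pair $(Y_L,f)$ on the $3$-regular tree, whose divergence tends to $0$ in mean. Every subsequential limit is admissible in the definition of $\bb$. Uniform integrability and \eqref{flux} prove (i).
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s4}
We write $o_L(1)$ for a quantity tending to $0$ as $L\to\infty$. The upper bound comes first.

\begin{lemma}\label{upper}
$\limsup_{\e\downarrow0}\chi^3\xi^{-1}\beta_p(u)\le(\bb+o_L(1))b_L$.
\end{lemma}
\begin{proof}
Fix $\e$. By Menger's theorem, $\omega\cup\omega^+$ contains $F_M(u)$ edge-disjoint paths between the two halves of the boundary of the cylinder. All but $o(M^{d-1})$ of them run from the bottom face to the top face, and we keep only these. View each as a path of clusters and links, and erase its loops. Send a unit of flow along each resulting path. With probability tending to one, all clusters meeting the cylinder have diameter at most $\log^2M$. In that case the sum of $u\cdot(c(B')-c(B))$ over the steps $B\to B'$ of each path is $(2+o(1))\sqrt M$.

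Move the origin to a uniform site of the cylinder and take a subsequential limit as $M\to\infty$. We get a stationary flow $f$ on the links, with zero divergence at every cluster. The intensity of $f(e)\,u\cdot(c(B')-c(B))$ is $\beta_p(u)$; the passage to the limit is justified by the integrability of $\diam\C$. Every link carrying flow lies on a bi-infinite path of links that visits no cluster twice.

In particular, a link at $B$ that carries flow belongs to a pair of links at $B$ with disjoint infinite open arms off $B$. Given $B$, the expected number of such pairs is at most $(2d|B|\delta\theta_p)^2$, by BK. Restrict $f$ to $\G$. By \eqref{bad}, the leak so created and $\xi^{-1}$ times the flux lost are both at most
\[
C\delta^2\theta_p^2L^{-5}\chi\le CL^{-7}\chi^{-3},
\]
with $C$ independent of $L$. Now let $\e\downarrow0$ and take a joint local limit of $(\G,f)$. The flux and the leak converge by Proposition \ref{local}, and Proposition \ref{tree}(i) applies.
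\end{proof}

The inequality in the other direction uses a little more sprinkling.

\begin{lemma}\label{lower}
We have $\bb>0$ and $\liminf_{\e\downarrow0}\chi^3\xi^{-1}\beta_{p+\e/L}(u)\ge(\bb-o_L(1))b_L$.
\end{lemma}

We prepare its proof with three lemmas. Until the end of that proof $L$ is fixed, and constants may depend on it.

\subsection{Sprinkled segments and concentration}
Let $v=Re_1$ and $I_x$ be as in Section \ref{s2}. \textbf{Select} each vertex independently with probability $\delta'=\e p_c^R/(RL)$. Let $\ho$ be the union of $\omega\cup\omega^+$ and the segments $I_x$ with $x$ selected. Then
\begin{equation}\label{dom}
\ho\text{ is stochastically dominated by }\PP_{p+\e/L}.
\end{equation}
Indeed, the law of $\ho$ given that $x$ is selected equals its law given that $I_x\subset\omega\cup\omega^+$. So it has density at most $p^{-R}$. Given the states in $\ho$ of any edges other than $e$, each vertex is thus selected with probability at most $p^{-R}\delta'$. Hence $e$ is open with conditional probability at most $p+Rp^{-R}\delta'$, which gives \eqref{dom}.

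For a vertex or edge $e$ of $\Z^d$, let $\deg_e$ be the total number of $\G$-neighbours of the blobs touching $e$. When a variable at $e$ is resampled, we add the values of $\deg_e$ before and after.

\begin{lemma}\label{var}
Let $X$ depend on the variables within distance $O(\xi)$ of the origin. Suppose that resampling a variable at $e$ changes $X$ by $O(1+\deg_e)$. Suppose also that resampling $\omega(e)$ leaves $X$ unchanged unless $e$ touches an $\ho$-cluster of size at least $\gamma\chi^2$, before or after. Then $\Var X=o(N^2)$.
\end{lemma}
\begin{proof}
The event $\{|\C|\ge\gamma\chi^2\}$ is decided by exploring $O(\e^{-2})$ edges. The likelihood ratio of this exploration at $p+\e/L$, with respect to $p_c$, has bounded tenth moment. By H\"older's inequality and \eqref{dom}, the event has probability $O(\e^{9/10})$ for $\ho$.

A variable other than $\omega(e)$ changes under resampling with probability $O(\e)$. Also $\E\deg_e^2=O(\e)$, by Proposition \ref{local}. The Efron--Stein inequality gives $\Var X=O(\xi^{d-9/5})$. This is $o(\xi^{2d-12})=o(N^2)$, since $d\ge11$.
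\end{proof}

The lemma applies to the sum, over blobs near the origin, of any bounded quantity that is determined by the $\G$-ball of radius $j$ and vanishes when that ball has more than $D$ vertices. Indeed, a term can change only if its blob is joined to one of $O(1+\deg_e)$ specified blobs by a path of at most $j$ vertices, each with at most $D$ neighbours.

\subsection{A local isoperimetric inequality}
Given $r$ and $D$, call a blob \textbf{rich} if its $\G$-ball of radius $r$ has at least $r^{d+1}$ vertices and its ball of radius $4r$ has at most $D$ vertices. Let $\mathcal R\subset\Z^d$ be the union of the rich blobs. For $A\subset\Z^d$, let $\partial A$ be the set of $\ho$-open edges between $A$ and $A^c$. Put $\ell=\lfloor\kappa\xi\rfloor$.

\begin{lemma}\label{iso}
For every $\alpha>0$ there are $R$, $\kappa\in(0,1)$ and $r_0$ such that, for all $r\ge r_0$ and all $D$, the following holds for some $c_1>0$. Let $Q,Q'\subset\Lambda_{5\ell}$ be cubes of side $\ell$ at distance at least $\ell$. With probability tending to one as $\e\downarrow0$, every $A\subset\Z^d$ with
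\begin{equation}\label{both}
|A\cap\mathcal R\cap Q|\ge\alpha\e\ell^d\quad\text{and}\quad|A^c\cap\mathcal R\cap Q'|\ge\alpha\e\ell^d
\end{equation}
has at least $c_1N$ edges of $\partial A$ in $\Lambda_{10r\xi}$.
\end{lemma}
\begin{proof}
Steps 1--3 prove the statement with probability at least $1/2$. Step 4 improves the probability.

\textbf{Step 1.} (Ports.) Let $S$ be the union of the clusters containing a ghost. Let $\mathcal F$ be generated by the ghosts, by $\omega^+$, and by the $\omega$-states of the edges touching $S$. Then $\G$ is $\mathcal F$-measurable. Given $\mathcal F$, the configuration $\omega$ off $S$ is independent percolation. By BK and \eqref{tg},
\[
\PP(x\in S)\le C\e,\qquad \PP(x,z\in S)\le C\e^2+C\e G_2(x-z).
\]
If $x\in S$ is selected, call $x+v$ its \emph{port}. Let $X$ and $X'$ be the sets of ports of $S\cap Q$ and $S\cap Q'$. Put $\Lambda=\Lambda_{12\ell}$, $m=\delta'\e\ell^d$ and
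\[
\Sigma=\sum_{x\in X\cup X'}\Big(\sum_{z\in S\cap\Lambda}G_1(x-z)+\sum_{z\in(X\cup X')\setminus\{x\}}G_2(x-z)\Big).
\]
The bounds on $S$ give $\E|X\cup X'|\le Cm$ and $\E\Sigma\le Cm(\kappa^2+G_3(v)+\delta')$. Let $\eta>0$. If $R$ is large, $\kappa$ is small and $\e$ is small, then with probability at least $0.9$,
\begin{equation}\label{ports}
|X\cup X'|\le Cm,\qquad\Sigma\le\eta m,\qquad m\ell^{4-d}\le\eta.
\end{equation}
Here and in Step 2, $c$ and $C$ do not depend on $\alpha,\eta,R,\kappa$.

\textbf{Step 2.} (Connecting ports.) Condition on $\mathcal F$ and on the selected vertices, and assume \eqref{ports}. For $x\in X$, let $K_x$ be the cluster of $x$ inside $\Lambda$ in its own independent copy $\omega^x$ of $\omega$. By Theorem \ref{inputs}(d), Russo's formula and BK, for $x'\in X'$ and small $\kappa$,
\[
\PP(x'\in K_x)\ge c\ell^{2-d}-C\e\ell^{4-d}\ge\tfrac12c\ell^{2-d}.
\]
The expected number of pairs of distinct points of $X'$ in $K_x$ is at most
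\[
C\sum_{x'\ne x''}\sum_{z\in\Lambda}G_1(x-z)G_1(z-x')G_1(z-x'')\le C\ell^{2-d}\Sigma+Cm^2\ell^{6-2d}\le C\eta m\ell^{2-d}.
\]
For the first inequality, distinguish whether $|z-x|\ge\ell/2$.

Suppose $X_0\subset X$ and $X_0'\subset X'$ each have at least $\alpha m/4$ points, and $\eta$ is small compared with $\alpha$. By inclusion-exclusion, each $K_x$ meets $X_0'$ with probability at least $c\alpha m\ell^{2-d}$. By Chernoff's bound, there is $c>0$ such that, with $k=c\alpha^2m^2\ell^{2-d}$,
\begin{equation}\label{chern}
\PP\big(\#\{x\in X_0:K_x\cap X_0'\ne\emptyset\}<2k\big)\le e^{-k}.
\end{equation}
Note that $k\ge c_2N$, where $c_2>0$ does not depend on $r$ or $D$.

Call $x\in X$ \emph{spoiled} if some $\omega^x$-open self-avoiding path in $\Lambda$ from $x$ to $X'$ meets $S$, or meets some $K_{x''}$ with $x''\ne x$. For $x\in X$ and $x'\in X'$,
\[
G_1(x-z)G_1(z-x')\le C\ell^{2-d}\big(G_1(x-z)+G_1(x'-z)\big).
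\]
By BK, the expected number of spoiled ports is thus at most $C\ell^{2-d}m\Sigma\le C\eta m^2\ell^{2-d}$. Fix $\eta$ so small that, with probability at least $0.9$, at most $k$ ports are spoiled.

We realize $\omega$ off $S$ as follows. Take the ports $x\in X$ in turn. Explore the cluster of $x$ in $\Lambda$ minus $S$ and the previously explored clusters, reading the edge states from $\omega^x$. Fill in the unread edges independently. This produces the correct law. The paths from unspoiled ports to $X'$ are open in $\omega$, and those from different ports are disjoint.

\textbf{Step 3.} (Few sets matter.) With probability at least $0.9$, at most $Cr^dN$ blobs meet $\Lambda_{10r\xi}$. Among the rich blobs meeting $Q\cup Q'$, choose a maximal family of \emph{hubs} at mutual $\G$-distances greater than $2r$. Their balls of radius $r$ are disjoint, so there are at most $CN/r$ hubs. Join each rich blob meeting $Q\cup Q'$ to a hub by a path of length at most $2r$. These choices are $\mathcal F$-measurable.

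Suppose $A$ satisfies \eqref{both} and has fewer than $c_1N$ boundary edges in $\Lambda_{10r\xi}$. Call one of these rich blobs \emph{exceptional} if the blobs and links on its path contain an edge of $\partial A$. By richness, one edge makes at most $D$ blobs exceptional. Every other blob lies entirely on the same side of the cut as its hub.

Let $V\subset A\cap Q$ and $V'\subset A^c\cap Q'$ consist of the vertices of non-exceptional rich blobs. For small $c_1$, both have size at least $\alpha\e\ell^d/2$. The pair $(V,V')$ is determined by a two-colouring of the hubs and a set of at most $Dc_1N$ blobs. Take $r$ large and then $c_1$ small. Then $(V,V')$ belongs to an $\mathcal F$-measurable family of at most $e^{c_2N/2}$ pairs of sets of size at least $\alpha\e\ell^d/2$.

Since $m/N\to\infty$, with probability tending to one every set in this family has at least $\alpha m/4$ ports. Take a union bound in \eqref{chern} and discard the spoiled ports. With probability at least $1/2$, the ports of every pair in the family are joined by $k$ disjoint $\omega$-open paths. Adding the segments at their ends gives $k$ open paths in $\ho$ from $V$ to $V'$, which use each edge at most $R+1$ times. This is a contradiction if $c_1<c_2/(R+1)$.

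\textbf{Step 4.} (Concentration.) Apply the above with $\alpha/2$. Then
\begin{align*}
Z=\min_A\Big\{|\partial A\cap\Lambda_{10r\xi}|&+\e^2\big(\alpha\e\ell^d-|A\cap\mathcal R\cap Q|\big)_+\\
&+\e^2\big(\alpha\e\ell^d-|A^c\cap\mathcal R\cap Q'|\big)_+\Big\}
\end{align*}
is at least $cN$ with probability at least $1/2$, for some $c>0$. Resampling a variable changes at most $R$ edges of $\ho$ and $O(1+\deg_e)$ rich blobs, each of size $O(\e^{-2})$. Moreover, $\ho$-clusters without rich vertices do not affect the minimum. So Lemma \ref{var} applies, and $Z\ge cN/2$ with probability tending to one. This proves the lemma.
\end{proof}

\subsection{The coarse-grained cut}
When $\T$ is infinite it grows exponentially, so its root is rich with probability close to one if $r$ and then $D$ are large. By Proposition \ref{local}, $\mathcal R$ then has intensity at least $c_0\e$, with $c_0>0$ independent of $r$ and $D$. We take $\alpha<c_0/4$.

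Let $Q_a=\ell a+[0,\ell)^d$ for $a\in\Z^d$. Call $a$ \textbf{good} if:
\begin{enumerate}[(G1)]
\item each $Q_b$ with $\|b-a\|_1\le3$ contains at least $3\alpha\e\ell^d$ vertices of $\mathcal R$;
\item the conclusion of Lemma \ref{iso}, translated by $\ell a$, holds for the pairs $(Q_b,Q_{a+3e_1})$ with $\|b-a\|_1\le1$;
\item the translate by $\ell a$ of one further event holds. This event, chosen later, depends on the variables within distance $O(\xi)$ and has probability tending to one.
\end{enumerate}
By Lemmas \ref{var} and \ref{iso}, a site is good with probability tending to one. The range of dependence is bounded as $\e\downarrow0$.

Let $F$ be the value of $F_M(u)$ for $\ho$. In what follows $\e$ is small and fixed, and $M\to\infty$. Let $A$ consist of the lower side of a minimal cutset inside the cylinder, and of the half-space $\{u\cdot x<0\}$ outside it. Only $o(M^{d-1})$ sites lie within bounded distance of the lateral boundary of the cylinder. So $\partial A$ has at most $F+o(M^{d-1})$ edges within bounded distance of the cylinder.

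Give $a$ \textbf{colour} $1$ if $Q_a\subset A$ or if $A$ contains more than half of $\mathcal R\cap Q_a$, and colour $0$ otherwise. Call $a$ \textbf{clean} if it is good and $\Lambda_{10r\xi}(\ell a)$ contains fewer than $c_1N$ edges of $\partial A$. By (G1) and (G2), a clean site has the same colour as its neighbours. Also, fewer than $\alpha\e\ell^d$ of the rich vertices in its box lie on the minority side. We say that $a$ is \emph{over the base} if the projection of $\ell a$ onto $u^\perp$ lies in the base.

\begin{lemma}\label{contour}
There is $C_1$, independent of (G3), with the following property. Let $K$ be large, and then $\e$ small. With probability tending to one as $M\to\infty$, there is $\phi:\Z^d\to\{0,1\}$, equal to $1$ below and to $0$ above a slab $\{|u\cdot\ell a|\le\sqrt M+O(1)\}$, such that:
\begin{enumerate}[(i)]
\item if $\|a-b\|_1\le K$ and $\phi(a)\ne\phi(b)$, then $a$ and $b$ have different colours;
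\item the number of edges over the base across which $\phi$ changes, plus the number of non-clean sites within distance $K$ of them, is at most $C_1F/N+o(M^{d-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the set of edges with differently coloured ends into $K$-connected components. Away from the cylinder these edges follow the hyperplane $u^\perp$. So there is one infinite component $\Gamma$, and the others form a finite set near the cylinder. Every lattice square contains an even number of edges of $\Gamma$. Hence $\Gamma$ is the set of edges across which some $\phi:\Z^d\to\{0,1\}$ changes, and we can take $\phi$ equal to the colour away from the cylinder. A path of length at most $K$ that crosses $\Gamma$ crosses no other component. This gives (i).

Let $\Gamma_0$ be the part of $\Gamma$ within a large bounded distance of the cylinder. It has at least $c_d(M/\ell)^{d-1}$ edges. Add the edges crossing $u^\perp$ in the same region. The result is $K$-connected, contains an edge near the origin, and has size at most $C_d|\Gamma_0|$.

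There are at most $C_K^j$ such connected sets of size $j$. For any fixed $\eta>0$, the probability that a given one has more than $\eta j$ non-good sites within distance $K$ is at most $C^j\PP(0\text{ is not good})^{cj}$, by finite-range dependence. For small $\e$, a union bound shows that with probability tending to one at most $|\Gamma_0|/4d$ non-good sites lie within distance $K$ of $\Gamma_0$.

The good sites there that are not clean number at most $CF/N+o(M^{d-1})$, where $C$ depends only on $d,r,\kappa,c_1$. No endpoint of an edge of $\Gamma_0$ is clean, and a site lies on $2d$ edges. Thus
\[
|\Gamma_0|\le|\Gamma_0|/2+2dCF/N+o(M^{d-1}),
\]
and (ii) follows.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Lemma \ref{lower}]
First use Lemma \ref{contour} with (G3) trivial, for one fixed $L$. Since $\phi$ changes across at least $c(M/\ell)^{d-1}$ edges over the base, \eqref{dom} gives $\beta_{p+\e/L}(u)\ge c\e^{5/2}$ along our subsequence. On the other hand, $L^{-5/2}\Theta(p_c-L\e)\asymp\e^{5/2}$ uniformly in $L$. If $\bb$ were zero, Lemma \ref{upper} and \eqref{bL} would give $\beta_{p_c+\e}(u)=o(\e^{5/2})$. Hence $\bb>0$.

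Now let $L$ be large and let $f$ be the flow of Proposition \ref{tree}(ii), so that $u\cdot J(f)>0$. Fix a small $\eta>0$.

\textbf{Step 1.} (Long walks on the tree.) When $\T$ is infinite, put, for adjacent vertices,
\[
g(B,B')=(1-\eta)f(B,B')_++\frac\eta{\deg B+\deg B'}.
\]
Then $T(B):=\sum_{B'}g(B,B')=\sum_{B'}g(B',B)\le1$. Put $T=0$ on finite trees, and let $\bar T>0$ be the intensity of $T$. Consider the Markov chain with transitions $g(B,B')/T(B)$. By mass transport, the tree seen from the chain is stationary when the root is biased by $T$.

This process is also ergodic. All transitions are positive, so an invariant event is invariant under moving the root. Such events are trivial for a Galton--Watson tree conditioned to survive; see \cite{LPP,AL}. The same holds with our marks: by the ergodic theorem, the event can be read from any subtree in which simple random walk eventually stays, and the two sides of a core link are independent and transient.

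By the ergodic theorem, the displacement of the chain after $n$ steps, divided by $n$, converges to
\[
V=(1-\eta)J(f)/\bar T.
\]

Choose the constants in the following order. Take $\alpha$ small in terms of $L,\eta,\bar T,c_0$. Take $R$ and $\kappa$ from Lemma \ref{iso}. Take $r$ and $D$ so large that the biased root is rich with probability at least $1-\eta$. This fixes $c_1$ and $C_1$. Finally take $\eta'$ small and then $n$ large.

Give each $n$-step walk from $B$ the weight $T(B)/(n+1)$ times its probability. Since $T$ is stationary, the weights satisfy:
\begin{equation}\label{load}
\begin{gathered}
\text{the total weight of the walks visiting a vertex is at most }1;\\
\text{that of the walks starting there, or of those ending there, is at most }\tfrac1{n+1}.
\end{gathered}
\end{equation}
Discard the walks with a non-rich endpoint, and those whose displacement differs from $nV$ by more than $\eta'n$. The remaining weight has intensity at least $(1-3\eta)\bar T/(n+1)$.

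\textbf{Step 2.} (Transfer to $\G$.) Approximate these weights in $L^1$ by a bounded nonnegative continuous function of the walk and of a finite marked ball. Make it vanish if an endpoint is not rich or if the displacement differs from $nV$ by more than $2\eta'n$. Divide the weight of each walk by the largest factor, if any, by which a constraint in \eqref{load} involving it is violated. The loss tends to zero with the $L^1$ error. Finally, set the weight to zero unless the ball on which it now depends is a tree with at most a large fixed number of vertices.

This local rule defines weights on $\G$ that satisfy \eqref{load}. Split the weight of a walk from $B$ to $B'$ equally among the pairs $(x,x')\in B\times B'$. Let $W(a,z)$ be the total weight with $x\in Q_a$ and $x'\in Q_{a+z}$. Put $w_z=\E W(0,z)$ and $w=\sum_zw_z$. By Proposition \ref{local}, for small $\e$,
\begin{equation}\label{w}
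w\ge(1-4\eta)\,\bar T\chi^{-3}\ell^d/(n+1).
\end{equation}
Let $\bar z$ be a lattice point nearest to $nV/\kappa$. Only the vectors $z$ in
\[
\mathcal Z=\{z:\|z-\bar z\|_1\le C_d\eta'n/\kappa\}
\]
occur. For (G3) we take the event
\[
|W(a,z)-w_z|\le\eta w/|\mathcal Z|\quad\text{for all }z\in\mathcal Z.
\]
Its probability tends to one by Lemma \ref{var}. We take $K\ge\max_{z\in\mathcal Z}\|z\|_1$.

\textbf{Step 3.} (The cut must stop these walks.) Work on the event of Lemma \ref{contour}. We may assume $F\le\chi^{-3}\xi\,(u\cdot J(f))M^{d-1}$, since otherwise there is nothing to prove. Then $F/N\le C(M/\xi)^{d-1}$.

Let $\mathcal A$ be the set of $a$ over the base with $\phi(a)=1$ and $\phi(a+\bar z)=0$. Along every progression $a+\Z\bar z$ the function $\phi$ goes from $1$ to $0$ within distance $O(\sqrt M)$ of $u^\perp$. Counting progressions gives
\begin{equation}\label{A}
|\mathcal A|\ge(1-o(1))\,(u\cdot\bar z)\,(M/\ell)^{d-1}.
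\end{equation}

Fix $z\in\mathcal Z$. Call $a\in\mathcal A$ \emph{useful for $z$} if $a+z\in\mathcal A+\bar z$ and both $a$ and $a+z$ are clean. Suppose $a+z\notin\mathcal A+\bar z$. Then, apart from lateral boundary terms, $\phi$ changes between $a$ and $a+z-\bar z$, or between $a+\bar z$ and $a+z$. By Lemma \ref{contour}(ii), the number of $a\in\mathcal A$ that are not useful for $z$ is therefore at most
\[
2(\|z-\bar z\|_1+1)\,C_1F/N+o(M^{d-1}).
\]
This is at most $\eta|\mathcal A|$ when $\eta'$ is small and $n$ is large, by \eqref{A} and because $C_1$ was fixed before $\eta'$ and $n$. By (G3), the sum of $W(a,z)$ over useful pairs is at least $(1-\eta)^2w|\mathcal A|$.

Discard the weight for which $x$ or $x'$ lies on the minority side of its box. At most $|\mathcal A|$ starting boxes and $|\mathcal A|$ ending boxes are involved, and all are clean. By \eqref{load}, the discarded weight is at most
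\[
\frac{2|\mathcal A|\,\alpha\e\ell^d}{(n+1)\gamma\chi^2}\le\eta w|\mathcal A|,
\]
by \eqref{w} and the choice of $\alpha$.

By Lemma \ref{contour}(i), every remaining pair $x,x'$ is separated by $A$. So one of the blobs or links on its walk contains an edge of $\partial A$. By \eqref{load}, one edge accounts for weight at most $1$. Using \eqref{w} and \eqref{A}, we conclude that
\[
F+o(M^{d-1})\ge(1-3\eta)w|\mathcal A|\ge(1-10\eta)\,\chi^{-3}\xi\,(u\cdot J(f))\,M^{d-1}.
\]
Let $M\to\infty$ and use \eqref{dom}. Then let $\e\downarrow0$, and finally $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Lemmas \ref{upper} and \ref{lower} hold along every subsequence on which $\pi$ exists, with errors $o_L(1)$ independent of the subsequence. By \eqref{bL},
\[
\limsup_{\e\downarrow0}\frac{\beta_{p_c+\e}(u)}{2L^{-5/2}\Theta(p_c-L\e)}\le\bb+o_L(1),\qquad
\liminf_{\e\downarrow0}\frac{\beta_{p_c+\lambda\e}(u)}{2L^{-5/2}\Theta(p_c-L\e)}\ge\bb-o_L(1).
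\]
In the second inequality put $\e'=\lambda\e$ and $L'=L/\lambda$. Then $L'\e'=L\e$ and $L'/L\to1$, and $L'$ takes all large values. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}
\begin{proof}[Proof of Theorem \ref{main}]
The denominator in Proposition \ref{key} does not depend on $u$, and $\bb>0$. Dividing the statements for $u$ and $e_1$ and letting $L\to\infty$, we get $\beta_p(u)/\beta_p(e_1)\to1$ for each $u$. The norms $\beta_p/\beta_p(e_1)$ are convex and converge pointwise, so they converge uniformly on the unit sphere.

Let $\mathbb B$ be the Euclidean unit ball and let $\eta\in(0,1)$. For $p$ close to $p_c$, the definition of $W_p$ now gives
\[
(1-\eta)\mathbb B\subset W_p/\beta_p(e_1)\subset(1+\eta)\mathbb B.
\]
So these sets and their volumes converge, and $\widehat W_p$ tends to the ball of volume one.

For the last assertion, apply Proposition \ref{key} to the pairs $(L,\e)$ and $(L/s,s\e)$. Both involve the same value $\Theta(p_c-L\e)$, and the ratio of the two denominators is $s^{5/2}$.
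\end{proof}

\end{document}
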